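\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\newcommand{\one}{{\bf 1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title[Horn's problem in an arbitrary factor]{Singular values of products and Horn's problem in an arbitrary factor of type II$_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Weyl inequality for the determinant function $\Lambda$ is one of the Horn inequalities relating the singular value functions of $x$, $y$ and $xy$. These inequalities were known to be sufficient for the existence of $x,y$ in an ultrapower. We show that they are sufficient in every factor of type II$_1$, in particular in the hyperfinite one, for all data whose logarithms lie in $L\log L$. We prove the corresponding theorem for eigenvalue functions of sums of self-adjoint operators. The proof combines a Kempf--Ness theorem for the determinant function with a construction of semistable quiver representations whose coefficient graphs are forests.
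\end{abstract}
\maketitle

\section{Introduction}

Building on work of Fack and Kosaki \cite{FaKo} and of Haagerup and Schultz \cite{HS}, Dodds, Dodds, Sukochev and Zanin \cite{DDSZ} showed that the determinant function
\[
\Lambda(t;x)=\exp\Big(\int_0^t\log\mu(s;x)\,ds\Big)
\]
satisfies the Weyl inequality
\begin{equation}\label{weyl}
\Lambda(t;xy)\le\Lambda(t;x)\Lambda(t;y)
\end{equation}
on the algebra $L_{\log_+}(\tau)$ of $\tau$-measurable operators. This is a necessary condition on the three singular value functions $\mu(x),\mu(y),\mu(xy)$. It leads to the question of which triples of functions actually occur in a given von Neumann algebra.

For invertible matrices, Klyachko \cite{Kl2} showed that this question is equivalent, on taking logarithms, to Horn's problem on the eigenvalues of a sum of Hermitian matrices. The answer to the latter is given by the Horn inequalities \cite{Kl1,KT,Fu}. Their continuous analogues hold in every finite factor, as was proved for sums by Bercovici, Collins, Dykema, Li and Timotin \cite{BCDLT} and for products by Bercovici, Collins, Dykema and Li \cite{BCDL}. The converse statements \cite{BL,BCDL} are obtained as limits of matrix solutions. They produce operators in an ultrapower, and in a factor given in advance they yield only approximate solutions.

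The difference between approximate and exact solutions is familiar from the Schur--Horn problem. There the approximate theorem is due to Arveson and Kadison \cite{AK} and the exact theorem to Ravichandran \cite{Ra}; see also \cite{KS}. For Horn's problem, exact solutions are known in special cases. For instance, projections whose sum is a suitable irrational scalar \cite{KRS} exist in no matrix algebra, but do exist in the hyperfinite factor $\R$, as shown by Ozawa in the appendix to \cite{MR}. We know of no earlier result for general data.

Our aim is to prove that \emph{the Horn inequalities are sufficient for exact solvability in every factor of type II$_1$}. The additive statement is Theorem~\ref{thmA} and the multiplicative statement is Theorem~\ref{thmB}. Both allow any number of operators whose eigenvalue functions, or logarithms of singular value functions, lie in $L\log L$. In particular they cover all bounded self-adjoint operators and all invertible elements of the factor. Corollary~\ref{corC} is the resulting converse to \eqref{weyl}.

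We do not try to make matrix solutions converge. In Section 4 we use the determinant function to attach a functional to a family of spectral flags, and show that an exact solution exists \emph{in the same algebra} whenever this functional is bounded below. It then remains to find flags which generate a hyperfinite algebra and have such a lower bound. In Section 5 we show that, after amplification, every semistable dimension vector of a quiver is realised by a semistable representation given by $0$--$1$ matrices supported on a forest. In Section 6 the forest structure gives hyperfiniteness, while integrality gives the lower bound. Section 7 passes from sums to products.

\section{Preliminaries and notation}

Throughout, $\M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $GL(\M)$ is its group of invertible elements. We write $S(\tau)$ for the algebra of affiliated operators with the measure topology, and $\mu(x)$ for the singular value function, regarded as a function on $(0,1)$. Functions which agree almost everywhere are identified. Matrix algebras carry the normalised trace. We refer to \cite{FaKo,DDSZ} for these notions.

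The algebra $L_{\log_+}(\tau)$ consists of all $x\in S(\tau)$ for which $\log_+\mu(x)$ is integrable. The Fuglede--Kadison determinant $\Delta(x)=\Lambda(1;x)$ is multiplicative on it \cite{HS}. If $x,y\in S(\tau)$, then
\begin{equation}\label{dil}
\mu(t;xy)\le\mu(t/2;x)\,\mu(t/2;y).
\end{equation}
If $x_n\to x$ in measure, then $\mu(x_n)\to\mu(x)$ almost everywhere. If the $x_n$ are also self-adjoint, then $\exp x_n\to\exp x$ in measure.

For self-adjoint $a\in S(\tau)$, let $e^a$ be the spectral measure of $a$ and set
\[
d(s;a)=\tau(e^a(s,\infty)),\qquad \lambda(t;a)=\inf\{s\in\mathbb R:d(s;a)\le t\},\quad 0<t<1 .
\]
We call $\lambda(a)$ the \emph{eigenvalue function} of $a$. For self-adjoint $a,b\in L_1(\tau)$ we have $\|\lambda(a)-\lambda(b)\|_1\le\|a-b\|_1$ and
\begin{equation}\label{layer}
a=\int_{\mathbb R}\big(e^a(s,\infty)-\chi_{(-\infty,0)}(s)\one\big)\,ds ,
\end{equation}
where the $L_1$-norm of the integrand has integral $\|a\|_1$. The class $L\log L$ consists of all $f$ with $\int_0^1|f|\log(1+|f|)<\infty$.

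We use Connes' theorem \cite{Co} in the following form.

\begin{prop}\label{connes}
Let $\B_1\subseteq\B_2\subseteq\cdots$ be von Neumann subalgebras of type I of a tracial von Neumann algebra, and let $\N\subseteq(\bigcup_k\B_k)''$ be a von Neumann subalgebra with separable predual. Then $\N$ has a trace-preserving embedding into every factor of type II$_1$.
\end{prop}

Indeed, $(\bigcup_k\B_k)''$ is injective, and so is $\N$, which is the range of a conditional expectation. Hence $\N$ embeds into $\R$, and $\R$ embeds into every factor of type II$_1$.

\section{The Horn inequalities}

Fix $m\ge3$. To a set $I=\{i_1<\dots<i_r\}\subseteq\{1,\dots,n\}$ corresponds the Schubert variety of $r$-dimensional subspaces $W\subseteq\mathbb C^n$ with $\dim(W\cap\mathbb C^{i_k})\ge k$ for all $k$. Let $T^n_r$ be the set of tuples $(I_1,\dots,I_m)$ whose Schubert classes have non-zero product. By \cite{Kl1} (see \cite{Fu}), decreasing vectors $\xi_1,\dots,\xi_m\in\mathbb R^n$ are the eigenvalue lists of Hermitian matrices with sum zero if and only if
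\begin{equation}\label{hornmat}
\sum_{j}\sum_{i=1}^n\xi_j(i)=0,\qquad \sum_j\sum_{i\in I_j}\xi_j(i)\le0\quad\text{for all }r<n,\ (I_j)\in T^n_r .
\end{equation}
These conditions define a rational polyhedral cone.

A tuple $(f_1,\dots,f_m)$ of decreasing integrable functions on $(0,1)$ is called a \emph{Horn tuple} if, for every $n$, the averages
\[
\xi_j(i)=n\int_{(i-1)/n}^{i/n}f_j(t)\,dt
\]
satisfy \eqref{hornmat}. We write $\check f(t)=-f(1-t)$. Our principal results are the following.

\begin{thm}\label{thmA}
Let $\M$ be a factor of type II$_1$ and let $f_1,\dots,f_m\in L\log L$ be decreasing. There exist self-adjoint $a_1,\dots,a_m\in S(\tau)$ with
\[
\lambda(a_j)=f_j\quad(1\le j\le m),\qquad a_1+\dots+a_m=0,
\]
if and only if $(f_1,\dots,f_m)$ is a Horn tuple.
\end{thm}

\begin{thm}\label{thmB}
Under the same assumptions, there exist $x_1,\dots,x_m\in L_{\log_+}(\tau)$ with
\[
\mu(x_j)=\exp f_j\quad(1\le j\le m),\qquad x_1x_2\cdots x_m=\one,
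\]
if and only if $(f_1,\dots,f_m)$ is a Horn tuple.
\end{thm}

Two special cases deserve separate statements.

\begin{cor}\label{corC}
Let $\M$ be a factor of type II$_1$ and let $f,g,h\in L\log L$ be decreasing. There exist $x,y\in L_{\log_+}(\tau)$ with
\[
\mu(x)=\exp f,\qquad\mu(y)=\exp g,\qquad\mu(xy)=\exp h
\]
if and only if $(f,g,\check h)$ is a Horn tuple.
\end{cor}

This follows from Theorem~\ref{thmB}, since $\log\mu(z^{-1})=\check h$ when $\log\mu(z)=h$. The Weyl inequality \eqref{weyl} corresponds to the choice $I_1=I_2=\{n-r+1,\dots,n\}$, $I_3=\{1,\dots,r\}$.

\begin{cor}
Let $a_1,\dots,a_m$ be self-adjoint elements of a factor $\M$ of type II$_1$ with purely atomic spectral measures. There exist unitaries $u_j\in\M$ with $\sum_ju_ja_ju_j^*=0$ if and only if $(\lambda(a_1),\dots,\lambda(a_m))$ is a Horn tuple.
\end{cor}

Indeed, in a finite factor such an operator is determined up to unitary equivalence by its eigenvalue function.

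The necessity of the Horn inequalities is essentially known, and we record it now.

\begin{prop}\label{nec}
Let $\M$ be a factor of type II$_1$.
\begin{enumerate}
\item[(i)] If $a_j\in L_1(\tau)$ are self-adjoint and $\sum_ja_j=0$, then $(\lambda(a_j))_j$ is a Horn tuple.
\item[(ii)] If $x_j\in L_{\log_+}(\tau)$ and $x_1\cdots x_m=\one$, then $(\log\mu(x_j))_j$ is a Horn tuple.
\end{enumerate}
\end{prop}

\begin{proof}
For $m=3$ and bounded operators, (i) is proved in \cite{BCDLT} and (ii) in \cite{BCDL}. The set of Horn tuples is closed in $L_1$, so (i) follows for $m=3$ by approximating $a_1$ and $a_2$ by bounded operators.

For (ii) with $m=3$, note that each $x_j^{-1}$ belongs to $L_{\log_+}(\tau)$. In the polar decompositions of $x_1$ and $x_2$, replace $|x_j|$ by $\min\{\max\{|x_j|,1/k\},k\}$. The resulting operators converge in measure as $k\to\infty$. By \eqref{dil}, applied to their product and to its inverse, the logarithms of the three singular value functions are dominated by an integrable function. They therefore converge in $L_1$.

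If $(f_1,f_2,\check g)$ and $(g,f_3,\dots,f_m)$ are Horn tuples, then so is $(f_1,\dots,f_m)$, as is seen by conjugating the corresponding matrices. The general case follows by induction on $m$.
\end{proof}

\section{The determinant function and a Kempf--Ness theorem}

In this section $\M$ need not be a factor. Let $g\in GL(\M)$ and put $\kappa(g)=\log\max\{\|g\|_\infty,\|g^{-1}\|_\infty\}$. For a projection $p\in\M$, let $g\cdot p$ be the range projection of $gp$ and set
\[
D(g,p)=\log\Lambda(\tau(p);gp)=\tfrac12\tau\big(\log(pg^*gp+\one-p)\big).
\]
Thus $D(g,\one)=\log\Delta(g)$, and $D(u,p)=0$ if $u$ is unitary. Below, the logarithm of an element of a corner of $\M$ is taken in that corner.

\begin{lem}\label{lemD}
Let $g,h,k\in GL(\M)$ with $k\ge0$, and let $p'\le p$ be projections. Then
\begin{enumerate}
\item[(i)] $D(hg,p)=D(h,g\cdot p)+D(g,p)$;
\item[(ii)] $D(g,p)-D(g,\one)=D((g^*)^{-1},\one-p)$;
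\item[(iii)] $|D(g,p)-D(g,p')|\le\kappa(g)\tau(p-p')$;
\item[(iv)] $\|k\cdot p-k^{-1}\cdot p\|_2^2\le4\big(D(k,p)+D(k^{-1},p)\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $gp=v|gp|$ is the polar decomposition, then $v^*v=p$, $vv^*=g\cdot p$ and $|hgp|^2=|gp|\,v^*h^*hv\,|gp|$. Multiplicativity of the determinant in $p\M p$ gives (i).

Put $y=pg^*gp\in GL(p\M p)$ and $q=p-p'$. The Schur complement factorisation gives
\[
\tau(\log y)=\tau(\log p'yp')-\tau(\log qy^{-1}q).
\]
This proves (iii), because $\exp(-2\kappa(g))p\le y\le\exp(2\kappa(g))p$. The case $p=\one$ is (ii).

For (iv), write $kp=v|kp|$ and $k^{-1}p=w|k^{-1}p|$. Then
\[
p=(k^{-1}p)^*(kp)=|k^{-1}p|\,w^*v\,|kp|.
\]
Taking determinants in $p\M p$ and using $-\log t\ge1-t$, we obtain
\[
D(k,p)+D(k^{-1},p)=-\tfrac12\tau(\log v^*ww^*v)\ge\tfrac12\tau(p-v^*ww^*v)=\tfrac14\|vv^*-ww^*\|_2^2 .\qedhere
\]
\end{proof}

The map $p\mapsto g\cdot p$ is a trace-preserving order automorphism of the projection lattice. Hence each self-adjoint $a\in L_1(\tau)$ determines a self-adjoint operator $g\cdot a$ with
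\[
e^{g\cdot a}(s,\infty)=g\cdot e^a(s,\infty),\qquad\lambda(g\cdot a)=\lambda(a).
\]
We define
\[
\Psi(g,a)=\int_{\mathbb R}\Big(D\big(g,e^a(s,\infty)\big)-\chi_{(-\infty,0)}(s)D(g,\one)\Big)\,ds .
\]
The integral converges absolutely by Lemma~\ref{lemD}(iii). By parts (i) and (iii) of that lemma,
\begin{align}
\Psi(hg,a)&=\Psi(h,g\cdot a)+\Psi(g,a),\label{cocycle}\\
|\Psi(g,a)-\Psi(g,\varphi(a))|&\le\kappa(g)\|a-\varphi(a)\|_1\label{lip}
\end{align}
for every bounded increasing function $\varphi$.

If $h=h^*$, $\|h\|_\infty\le1$ and $|\epsilon|\le1$, then $\|\frac12\log(p\exp(2\epsilon h)p)-\epsilon php\|_\infty\le C\epsilon^2$ with an absolute constant $C$. Hence $|D(\exp\epsilon h,p)-\epsilon\tau(hp)|\le C\epsilon^2\tau(p)$. We use this directly for $s>0$, and through Lemma~\ref{lemD}(ii) for $s<0$. Together with \eqref{layer} it gives
\begin{equation}\label{taylor}
|\Psi(\exp\epsilon h,a)-\epsilon\tau(ha)|\le C\epsilon^2\|a\|_1 .
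\end{equation}

The next result is an analogue of the theorem of Kempf and Ness \cite{KN}. No compactness is available, and its place is taken by Lemma~\ref{lemD}(iv).

\begin{thm}\label{thmKN}
Let $a_1,\dots,a_m\in L_1(\tau)$ be self-adjoint, and suppose that $\Psi(g)=\sum_j\Psi(g,a_j)$ is bounded below on $GL(\M)$. Then there exist self-adjoint $b_j\in L_1(\tau)$ with $\lambda(b_j)=\lambda(a_j)$ and $\sum_jb_j=0$.
\end{thm}

\begin{proof}
Choose $g_n$ with $\Psi(g_n)\le\inf\Psi+4^{-n}$. Left multiplication by a unitary does not change $\Psi$, so we may arrange inductively that each $g_{n+1}g_n^{-1}$ is positive. Put $b_j^{(n)}=g_n\cdot a_j$.

Fix $n$, let $k=(g_{n+1}g_n^{-1})^{1/2}$, and let $p_j(s)=(kg_n)\cdot e^{a_j}(s,\infty)$. Since $g_{n+1}=k(kg_n)$ and $g_n=k^{-1}(kg_n)$, formula \eqref{cocycle} gives
\[
\sum_j\int_{\mathbb R}\big(D(k,p_j(s))+D(k^{-1},p_j(s))\big)\,ds=\Psi(g_{n+1})+\Psi(g_n)-2\Psi(kg_n)\le2\cdot4^{-n}.
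\]
The projections $k\cdot p_j(s)$ and $k^{-1}\cdot p_j(s)$ are the spectral projections of $b_j^{(n+1)}$ and $b_j^{(n)}$ for $(s,\infty)$. If $\delta_j(s)$ denotes their difference, then $\int\|\delta_j(s)\|_2^2\,ds\le8\cdot4^{-n}$ by Lemma~\ref{lemD}(iv). The support of $\delta_j(s)$ has trace at most $2\min\{d(s;a_j),1-d(s;a_j)\}$, and this function has integral at most $2\|a_j\|_1$. By \eqref{layer} and the Cauchy--Schwarz inequality,
\[
\|b_j^{(n+1)}-b_j^{(n)}\|_1\le\int_{\mathbb R}\|\delta_j(s)\|_1\,ds\le4\cdot2^{-n}\|a_j\|_1^{1/2}.
\]
Therefore $b_j^{(n)}$ converges in $L_1(\tau)$ to some $b_j$, and $\lambda(b_j)=\lambda(a_j)$.

For $h$ and $\epsilon$ as in \eqref{taylor}, we have
\[
-4^{-n}\le\Psi(\exp(\epsilon h)g_n)-\Psi(g_n)\le\epsilon\,\tau\Big(h\sum_jb_j^{(n)}\Big)+C\epsilon^2\sum_j\|a_j\|_1 .
\]
Let $n\to\infty$, and then let $\epsilon\to0$ from both sides. It follows that $\tau(h\sum_jb_j)=0$ for every self-adjoint $h$, so that $\sum_jb_j=0$.
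\end{proof}

\section{Semistable forest representations}

Let $Q$ be a quiver with $N$ vertices and no oriented cycles. All representations are complex and finite-dimensional. The Euler form
\[
\langle\dim V,\dim W\rangle=\dim\Hom(V,W)-\dim\Ext(V,W)
\]
is a non-degenerate bilinear form on $\mathbb Z^N$, and higher extension groups vanish. We write $\beta\perp\alpha$ if $\Hom(W,V)=0=\Ext(W,V)$ for generic $W,V$ of dimension vectors $\beta,\alpha$. A dimension vector is \emph{sincere} if none of its entries is zero. A representation $E$ is \emph{exceptional} if $\Hom(E,E)=\mathbb C$ and $\Ext(E,E)=0$; its powers are then the generic representations of their dimension vectors.

A \emph{weight} is a linear map $\theta:\mathbb Z^N\to\mathbb Z$, and $\theta(V)$ means $\theta(\dim V)$. Following King \cite{Ki}, $V$ is \emph{$\theta$-semistable} if $\theta(V)=0$ and $\theta(U)\le0$ for all subrepresentations $U$. It is \emph{$\theta$-stable} if, in addition, $V\neq0$ and the inequality is strict for $0\ne U\ne V$. These are open conditions. A dimension vector is called (semi)stable if some representation of that dimension is.

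Given bases of the spaces of $V$, the \emph{coefficient graph} has the basis vectors as vertices, and one edge for each non-zero matrix entry of each arrow. We call $V$ a \emph{forest representation} if, in suitable bases, all entries are $0$ or $1$ and the coefficient graph has no cycles.

The purpose of this section is to prove the following theorem.

\begin{thm}\label{thmF}
If $\alpha$ is $\theta$-semistable, then some positive integer multiple of $\alpha$ is the dimension vector of a $\theta$-semistable forest representation.
\end{thm}

We shall use four known results.

\smallskip
\noindent\textbf{(Q1)} \cite{Ri} Every exceptional representation is a forest representation.

\smallskip
\noindent\textbf{(Q2)} \cite{Ki,Sc2,DW1} For dimension vectors $\alpha,\beta$, the following are equivalent: $\beta\perp\alpha$; $\alpha$ is $\langle\beta,\cdot\rangle$-semistable; $\beta$ is $-\langle\cdot,\alpha\rangle$-semistable. If some sincere vector is $\theta$-semistable, then $\theta=\langle\beta,\cdot\rangle$ for a dimension vector $\beta$.

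\smallskip
\noindent\textbf{(Q3)} \cite[Sections 3 and 4]{DW2} If $\beta$ is $\sigma$-semistable, then $\beta=\sum_{i=1}^sc_i\gamma_i$, where the $c_i$ are positive integers, the $\gamma_i$ are $\sigma$-stable, and $\gamma_i\perp\gamma_j$ for $i<j$. Moreover, there is a sequence of at most $N$ exceptional representations, divided into $s$ non-empty blocks, such that $\gamma_i$ is a positive combination of the dimension vectors in the $i$th block. (The $\sigma$-stable decomposition is a Schur sequence, and every Schur sequence refines to an exceptional sequence.)

\smallskip
\noindent\textbf{(Q4)} \cite{GL,Sc1} If $E$ is exceptional, then
\[
E^\perp=\{V:\Hom(E,V)=0=\Ext(E,V)\}
\]
is closed under kernels, cokernels and extensions. It is equivalent to the category of representations of a quiver $Q'$ with $N-1$ vertices and no oriented cycles.

\smallskip
The next two lemmas use constructions of Ringel \cite{Ri} and Weist \cite{We1,We2}. The first concerns the quiver with two vertices and $l$ arrows from the first to the second.

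\begin{lem}\label{lemK}
Let $u,v$ be coprime positive integers with $u^2+v^2\le luv$. Then this quiver has a forest representation of dimension $(u,v)$ which is semistable for the weight $(u',v')\mapsto vu'-uv'$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the $l$-regular tree, with its edges properly coloured by $1,\dots,l$ and oriented so that each vertex is a source or a sink. Call a finitely supported representation $(X_e)$ of $\Gamma$ on Hilbert spaces \emph{balanced of type $(u,v)$} if the total dimensions at the sources and at the sinks are $u$ and $v$, and
\[
\sum_eX_e^*X_e=v\one\ \text{ at each source},\qquad\sum_eX_eX_e^*=u\one\ \text{ at each sink}.
\]
We show by induction on $u+v$ that there is an exceptional balanced representation of type $(u,v)$. Passing to adjoints interchanges $u$ and $v$, so we may assume that $u\le v$.

Suppose that $v\le(l-1)u$. Divide $[0,uv]$ into $u$ intervals of length $v$ (the sources), and also into $v$ intervals of length $u$ (the sinks). Join two intervals if they overlap in positive length. Since $u,v$ are coprime, this graph is a tree. Its degrees are at most $l$, so it embeds in $\Gamma$. Place $\mathbb C$ at each of its vertices, and on each edge the square root of the length of the overlap. This representation is exceptional and balanced.

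Suppose that $v>(l-1)u$. Then $v'=lu-v$ satisfies $0<v'<u$, and $(u,v')$ satisfies the hypotheses. Let $X$ be exceptional and balanced of type $(u,v')$. At each sink, the row operator $X_{\rm row}$ formed by the $l$ incoming maps is $\sqrt u$ times a co-isometry. Replace the space at this sink by $\ker X_{\rm row}$, and replace $X_{\rm row}$ by $\sqrt u$ times the orthogonal projection onto this kernel. The new representation $Y$ is the adjoint of the Bernstein--Gelfand--Ponomarev reflection \cite{BGP} of $X$ at the sinks, so it is exceptional. Since $Y_e^*Y_e=u\one-X_e^*X_e$ for each edge, $Y$ is balanced of type $(u,v)$. This completes the induction.

Now add up the spaces at the sources, the spaces at the sinks, and the maps of each colour. We obtain a representation $(X_c)_{c=1}^l$ of the two-vertex quiver, which is a forest representation by (Q1). It satisfies $\sum_cX_c^*X_c=v\one$ and $\sum_cX_cX_c^*=u\one$. If $P_1,P_2$ are the projections onto a subrepresentation of dimension $(u',v')$, then, in Hilbert--Schmidt norms,
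\[
vu'=\sum_c\|X_cP_1\|^2\le\sum_c\|P_2X_c\|^2=uv'.\qedhere
\]
\end{proof}

\begin{lem}\label{lemG}
The equivalence $\Phi$ from representations of $Q'$ onto $E^\perp$ in {\rm(Q4)} can be chosen so that it maps forest representations to forest representations.
\end{lem}

\begin{proof}
The simple objects $E_1,\dots,E_{N-1}$ of $E^\perp$ are exceptional, and we give them bases as in (Q1). The space $\Ext(E_i,E_j)$ is a quotient of $\bigoplus_{\rho:x\to y}\Hom((E_i)_x,(E_j)_y)$, where $\rho$ runs over the arrows of $Q$. It therefore has a basis represented by matrix units, and we identify these with the arrows $\xi:i\to j$ of $Q'$.

For a representation $X$ of $Q'$, let $\Phi(X)=\bigoplus_iE_i\otimes X_i$, where $\rho$ acts by
\[
\bigoplus_iE_i(\rho)\otimes\one+\sum_\xi\xi\otimes X(\xi),
\]
the second sum being over the matrix units belonging to $\rho$. The functor $\Phi$ is exact, and is bijective on $\Hom$ and $\Ext$ between simple objects. By the five lemma and induction on length, the same is true for all objects. Hence $\Phi$ is an equivalence onto $E^\perp$.

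The coefficient graph of $\Phi(X)$ is obtained from that of $X$ by replacing each vertex over $i$ by a copy of the graph of $E_i$, and each edge by a single edge. This creates no cycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmF}]
We use induction on $N$, the case $N=1$ being trivial. A vector which is not sincere is covered by the inductive hypothesis for a smaller quiver. We may therefore assume, by (Q2), that $\theta=\langle\beta,\cdot\rangle$ for a dimension vector $\beta$.

Again by (Q2), the $\theta$-semistable vectors are the integer points of the rational polyhedral cone
\[
\Sigma=\{\alpha\ge0:\langle\beta,\alpha\rangle=0,\ \langle\beta',\alpha\rangle\ge0\ \text{ for all }\beta'\},
\]
where $\beta'$ runs over the dimension vectors of subrepresentations of a generic representation of dimension $\beta$. Direct sums of semistable forest representations are semistable forest representations. So it suffices to treat a sincere $\alpha$ which spans an extremal ray of $\Sigma$.

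Let $N=2$. Passing to a stable composition factor, which lies on the same ray, we may assume that $\alpha=(u,v)$ is the dimension vector of a stable representation $V$. Then $\langle\alpha,\alpha\rangle=1-\dim\Ext(V,V)$. If this equals $1$, then $V$ is exceptional and (Q1) applies. Otherwise $u^2+v^2\le luv$. By stability, $\theta$ is a positive multiple of the weight in Lemma~\ref{lemK}, and that lemma applies to $\alpha/\gcd(u,v)$.

Let $N\ge3$. By (Q2), $\beta$ is semistable for $\sigma=-\langle\cdot,\alpha\rangle$. Write $\beta=\sum_{i=1}^sc_i\gamma_i$ as in (Q3). We claim that $s\ge N-1$. Suppose that $\eta\in\mathbb Z^N$ and $\langle\gamma_i,\eta\rangle=0$ for all $i$. For large integers $K$, the vectors $K\alpha\pm\eta$ are positive, and each $\gamma_i$ remains stable for $-\langle\cdot,K\alpha\pm\eta\rangle$. Then $\beta$ is semistable for these two weights, so $K\alpha\pm\eta\in\Sigma$. By extremality, $\eta$ is proportional to $\alpha$. The claim follows, since the Euler form is non-degenerate.

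Thus at most one block in (Q3) has more than one term. As $s\ge2$, one of $\gamma_1,\gamma_s$ is a multiple of $\dim E$ for an exceptional $E$. This vector is $\sigma$-stable, so by (Q2) a generic representation of dimension $\alpha$ lies in $E^\perp$. There is therefore a $\theta$-semistable representation $\Phi(X)$ of dimension $\alpha$, and $X$ is semistable for the weight $\theta\circ\Phi$ of $Q'$. By the inductive hypothesis and Lemma~\ref{lemG}, there is a forest representation $T\in E^\perp$, of dimension a multiple of $\alpha$, such that $\theta(U)\le0$ for every subrepresentation $U\subseteq T$ \emph{belonging to $E^\perp$}. It remains to prove the same inequality for an arbitrary subrepresentation $U\subseteq T$.

Suppose that $\gamma_s$ is a multiple of $\dim E$. For each $i$ there is a representation $W_i$ of dimension $\gamma_i$ with $\Ext(W_i,E)=0$. Then $\Ext(W_i,Y)=0$ for every quotient $Y$ of $E$, and hence $\theta(Y)=\sum_ic_i\langle\gamma_i,\dim Y\rangle\ge0$. Choose $U'\supseteq U$ in $T$ maximal such that $U'/U$ has a filtration by quotients of $E$. Then $\Hom(E,T/U')=0$ by maximality, and $\Ext(E,T/U')=0$ because $\Ext(E,T)=0$. So $T/U'$ lies in $E^\perp$, and therefore so does $U'$. Consequently $\theta(U)\le\theta(U')\le0$.

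Suppose instead that $\gamma_1$ is a multiple of $\dim E$. Then $E$ is not projective, because $\alpha$ is sincere and $\langle\dim E,\alpha\rangle=0$. Let $E'$ be the Auslander--Reiten translate of $E$. For every $V$, the spaces $\Hom(V,E')$ and $\Ext(V,E')$ are dual to $\Ext(E,V)$ and $\Hom(E,V)$ respectively. Choosing $W_i$ of dimension $\gamma_i$ with $\Ext(E,W_i)=0$, we get $\Hom(W_i,E')=0$. Hence $\theta(Y)\le0$ for every $Y\subseteq E'$. Choose $U'\subseteq U$ minimal such that $U/U'$ has a filtration by subrepresentations of $E'$. Then $\Hom(U',E')=0$ by minimality, and $\Ext(U',E')=0$ because $\Ext(T,E')=0$. So $U'\in E^\perp$, and again $\theta(U)\le\theta(U')\le0$.
\end{proof}

\section{Integral flags and the additive problem}

A subspace $U\subseteq\mathbb C^n$ is \emph{rational} if it is spanned by integer vectors. For such $U$ and $g\in GL_n(\mathbb C)$, set
\[
\ell_g(U)=\tfrac12\log\det(B^*g^*gB),
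\]
where the columns of $B$ form a basis of the lattice $U\cap\mathbb Z^n$, and $\ell_g(0)=0$. If $P_U$ is the orthogonal projection onto $U$, then
\begin{equation}\label{ellD}
\ell_g(U)=\ell_{\one}(U)+nD(g,P_U).
\end{equation}

The following lemma is a Gaussian form of the discrete Brascamp--Lieb inequality of \cite{CDKSY}. Integrality is used for a similar purpose in \cite{GGOW}. We give a short proof based on the canonical filtration of a lattice \cite{Gr}.

\begin{lem}\label{lemL}
Let $F_1,\dots,F_q\subseteq\mathbb C^n$ be rational subspaces and let $c>0$. Suppose that $\sum_\nu\dim(F_\nu\cap U)\le c\dim U$ for every rational $U$, with equality for $U=\mathbb C^n$. Then
\[
\sum_\nu\ell_g(F_\nu)\ge c\log|\det g|,\qquad g\in GL_n(\mathbb C).
\]
\end{lem}

\begin{proof}
Write $\ell=\ell_g$. We first note that
\begin{equation}\label{submod}
\ell(U\cap U')+\ell(U+U')\le\ell(U)+\ell(U').
\end{equation}
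To see this, extend a basis of $U\cap U'\cap\mathbb Z^n$ to bases of $U\cap\mathbb Z^n$ and of $U'\cap\mathbb Z^n$. Their union spans a sublattice of finite index in $(U+U')\cap\mathbb Z^n$, and \eqref{submod} follows from Fischer's determinant inequality modulo $g(U\cap U')$. Also, $\exp\ell_{\one}(U)$ is the length of an integer exterior vector which determines $U$. So only finitely many $U$ have $\ell(U)$ below a given bound.

We may therefore define $0=U_0\subset U_1\subset\dots\subset U_r=\mathbb C^n$ by choosing $U_i\supsetneq U_{i-1}$ to minimise
\[
s_i=\frac{\ell(U_i)-\ell(U_{i-1})}{\dim U_i-\dim U_{i-1}} .
\]
Minimality implies that $s_1\le\dots\le s_r$. If $F$ is rational, then \eqref{submod} gives
\begin{align*}
\ell(F\cap U_i)-\ell(F\cap U_{i-1})&\ge\ell\big((F\cap U_i)+U_{i-1}\big)-\ell(U_{i-1})\\
&\ge s_i\big(\dim(F\cap U_i)-\dim(F\cap U_{i-1})\big).
\end{align*}
Summing over $i$, we obtain
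\[
\ell(F)\ge s_r\dim F-\sum_{i<r}(s_{i+1}-s_i)\dim(F\cap U_i),
\]
with equality for $F=\mathbb C^n$. Add these inequalities for $F=F_\nu$ and use the hypothesis. The result is $\sum_\nu\ell(F_\nu)\ge c\,\ell(\mathbb C^n)=c\log|\det g|$.
\end{proof}

Let $H(t)=-t\log t-(1-t)\log(1-t)$. The matrices $a_j$ in the next proposition need not have sum zero; only their spectral flags matter. The idea of cutting a coefficient graph into bounded pieces comes from Elek's hyperfinite families of modules \cite{El}.

\begin{prop}\label{propM}
Let $A_1,\dots,A_m$ be Hermitian matrices with rational eigenvalues and sum zero. There exist $n$, Hermitian $a_j\in M_n(\mathbb C)$ with $\lambda(a_j)=\lambda(A_j)$, and unital $*$-subalgebras $\B_1\subseteq\B_2\subseteq\cdots$ of $M_n(\mathbb C)$ such that:
\begin{enumerate}
\item[(i)] $\B_k$ is a direct sum of full matrix algebras of order at most $2^k$;
\item[(ii)] each $e^{a_j}(s,\infty)$ is within $\|\cdot\|_2$-distance $2^{1-k/2}$ of a projection in $\B_k$;
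\item[(iii)] for every $g\in GL_n(\mathbb C)$,
\[
\sum_j\Psi(g,a_j)\ge-\frac12\sum_j\int_{\mathbb R}H(d(s;a_j))\,ds .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By homogeneity we may assume that the eigenvalues are integers in $[-L,L]$, where $L\ge1$ is an integer. The projections $P_{ji}=e^{A_j}[i-L,\infty)$, $1\le i\le2L$, satisfy $\sum_{j,i}P_{ji}=mL\one$.

Let $Q$ be the star-shaped quiver with central vertex $0$ and arms
\[
(j,2L)\to\dots\to(j,1)\to0,\qquad1\le j\le m,
\]
and let $\theta(U)=\sum_{j,i}\dim U_{ji}-mL\dim U_0$. The ranges of the $P_{ji}$, with their inclusions, form a representation of $Q$. It is $\theta$-semistable, because $\dim U_{ji}\le\operatorname{Tr}(P_{ji}P_{U_0})$ for every subrepresentation $U$. By Theorem~\ref{thmF}, a multiple of its dimension vector is that of a $\theta$-semistable forest representation $T$. Let $G$ be the coefficient graph of $T$, and identify $T_0$ with $\mathbb C^n$ by means of the distinguished basis.

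Let $B_{ji}:T_{ji}\to\mathbb C^n$ be the composite map along the arm, and let $F_{ji}$ be its range. The kernel of $B_{ji}$ generates a subrepresentation which vanishes at the vertex $0$. Semistability forces it to be zero, so $B_{ji}$ is injective. Semistability also shows that the rational subspaces $F_{ji}$ satisfy the hypothesis of Lemma~\ref{lemL} with $c=mL$. We set
\[
a_j=\sum_{i=1}^{2L}P_{F_{ji}}-L\one .
\]
Then $\lambda(a_j)=\lambda(A_j)$.

To prove (iii), fix $B=B_{ji}$ and let $r$ be its rank. The entries of $B$ count directed paths in $G$. By the Cauchy--Binet formula, an $r\times r$ minor of $B$ is a signed count of families of vertex-disjoint directed paths with prescribed sets of initial and final vertices. There is at most one such family. Otherwise the symmetric difference of two of them would be a non-empty subgraph of $G$ with all degrees even, and would contain a cycle. So all these minors are $0$ or $\pm1$, and
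\[
\ell_{\one}(F_{ji})\le\tfrac12\log\det(B^*B)\le\tfrac12\log\binom nr\le\tfrac n2H(r/n).
\]
By \eqref{ellD} and Lemma~\ref{lemL},
\[
\sum_j\Psi(g,a_j)=\sum_{j,i}D(g,P_{F_{ji}})-mL\,D(g,\one)\ge-\frac1n\sum_{j,i}\ell_{\one}(F_{ji}),
\]
and (iii) follows.

We turn to (i) and (ii). Call the $n$ vertices of $G$ over $0$ \emph{central}. For each $k$ there is a set $Z_k'$ of at most $2^{-k}n$ vertices such that every component of $G\setminus Z_k'$ has at most $2^k$ central vertices. To find it, root each component of $G$. Choose a vertex, as far from the root as possible, whose descendant subtree has more than $2^k$ central vertices. Put this vertex in $Z_k'$, discard the subtree, and repeat.

The sets $Z_k=\bigcup_{k'\ge k}Z'_{k'}$ decrease with $k$, and $|Z_k|\le2^{1-k}n$. Partition the central vertices according to the components of $G\setminus Z_k$, those in $Z_k$ forming singletons. Let $\B_k$ be the corresponding algebra of block diagonal matrices. These algebras increase and satisfy (i).

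Let $B'$ be the matrix which counts only those paths of $B=B_{ji}$ that avoid $Z_k$. Each column of $B'$ is supported in one block, so the range projection $p'$ of $B'$ lies in $\B_k$. Grouping the remaining paths by their first vertex in $Z_k$ shows that $B-B'$ has rank at most $|Z_k|$. The ranges of $B$ and $B'$ thus have a common subspace of codimension at most $|Z_k|$ in each. Hence $\|P_{F_{ji}}-p'\|_2^2\le2|Z_k|/n\le2^{2-k}$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Necessity is Proposition~\ref{nec}(i). Suppose that $(f_1,\dots,f_m)$ is a Horn tuple. Average the $f_j$ over the intervals $((i-1)/n,i/n)$, and then move to a rational point of the cone \eqref{hornmat}, changing each coordinate by at most $1/n$. This gives step functions $f_j^{(n)}$ which converge to $f_j$ in $L_1$, and which are the eigenvalue functions of Hermitian matrices with rational eigenvalues and sum zero. Let $a_j^{(n)}$ and $\B_k^{(n)}$ be the matrices and algebras which Proposition~\ref{propM} provides.

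Summation by parts gives
\[
\int_{\mathbb R}H(d(s;a_j^{(n)}))\,ds=\int_0^1f_j^{(n)}(t)H'(t)\,dt .
\]
Use the inequality $uv\le u\log(1+u)+\exp v$, valid for $u,v\ge0$, with $u=|f_j^{(n)}|$ and $v=|H'|/2$. The function $\exp(|H'|/2)$ is integrable, and $\int|f_j^{(n)}|\log(1+|f_j^{(n)}|)$ is bounded in $n$ by Jensen's inequality, since $f_j\in L\log L$. So there is a constant $C$ with
\begin{equation}\label{uniform}
\sum_j\Psi(g,a_j^{(n)})\ge-C\qquad\text{for all $n$ and all invertible $g$}.
\end{equation}

We now work in the tracial ultraproduct of these matrix algebras along a free ultrafilter $\omega$. Let $\Theta\subseteq\mathbb R$ be a countable dense set which contains no atom of the distribution of any $f_j$. For $s\in\Theta$, let $p_j(s)$ be the projection represented by $(e^{a_j^{(n)}}(s,\infty))_n$. These projections decrease in $s$, and $\tau(p_j(s))$ is the measure of $\{f_j>s\}$. Let $\N$ be the von Neumann algebra generated by all the $p_j(s)$. There are self-adjoint $a_j\in L_1(\N)$ with $\lambda(a_j)=f_j$ and $e^{a_j}(s,\infty)=p_j(s)$ for $s\in\Theta$.

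The ultraproducts $\B_k=\prod_\omega\B_k^{(n)}$ form an increasing sequence of von Neumann subalgebras. Each is of type I, because it satisfies the standard polynomial identity of degree $2^{k+1}$. By Proposition~\ref{propM}(ii), $\N\subseteq(\bigcup_k\B_k)''$. Proposition~\ref{connes} now shows that $\N$ embeds into $\M$.

Let $g\in GL(\N)$. Using the polar decomposition, represent $g$ by invertible matrices $g_n$ with $\kappa(g_n)\le\kappa(g)$. Given $\epsilon>0$, choose an increasing left-continuous step function $\varphi$, with finitely many jumps, all in $\Theta$, such that $\|f_j-\varphi(f_j)\|_1<\epsilon$ for every $j$. Then $\|a_j^{(n)}-\varphi(a_j^{(n)})\|_1<\epsilon$ for large $n$. Moreover, $\Psi(g_n,\varphi(a_j^{(n)}))$ is a fixed finite linear combination of $D(g_n,\one)$ and of terms $D(g_n,e^{a_j^{(n)}}(s,\infty))$ with $s\in\Theta$. It therefore converges along $\omega$ to $\Psi(g,\varphi(a_j))$. By \eqref{lip} and \eqref{uniform},
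\[
\sum_j\Psi(g,a_j)\ge-C-2m\kappa(g)\epsilon .
\]
As $\epsilon$ is arbitrary, $\sum_j\Psi(\cdot,a_j)\ge-C$ on $GL(\N)$.

Theorem~\ref{thmKN}, applied in $\N$, gives self-adjoint $b_j\in L_1(\N)$ with $\lambda(b_j)=f_j$ and $\sum_jb_j=0$. Their images under the embedding of $\N$ into $\M$ are the required operators.
\end{proof}

\section{Singular values of products}

To pass from sums to products without leaving the algebra, we use the monodromy of a Fuchsian system with real poles. For matrices this device appears in the work of Alekseev and Malkin \cite{AM}.

\begin{prop}\label{propP}
Let $a_1,\dots,a_m\in L_1(\tau)$ be self-adjoint with $\sum_ja_j=0$. Then there are unitaries $u_j\in\M$ such that
\begin{equation}\label{prod}
u_m\exp(a_m)\cdots u_1\exp(a_1)=\one .
\end{equation}
\end{prop}

\begin{proof}
Assume first that the $a_j$ are bounded, and consider the equation
\[
Y'(z)=A(z)Y(z),\qquad A(z)=\frac i\pi\sum_{j=1}^m\frac{a_j}{z-j}.
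\]
Since $\sum_ja_j=0$, the form $A(z)\,dz$ is holomorphic at $\infty$. For real $z$, the operator $A(z)$ is skew-adjoint.

Let $0<\epsilon\le1/4$, and let $U_j^\epsilon$ be the unitary propagator along the real axis from $j+\epsilon$ to $j+1-\epsilon$. Indices are read cyclically, so that for $j=m$ the path runs through $\infty$ to $1-\epsilon$. The propagator along the upper semicircle from $j-\epsilon$ to $j+\epsilon$ is $\exp(a_j)+O(\epsilon)$ in norm. Together these paths bound a simply connected region containing no poles. Hence
\[
U_m^\epsilon\exp(a_m)\cdots U_1^\epsilon\exp(a_1)=\one+O(\epsilon).
\]
Put $w_j=\exp(i\pi^{-1}a_j\log\epsilon)$ and $u_j^\epsilon=w_{j+1}^*U_j^\epsilon w_j$. As $w_j$ commutes with $a_j$, the same relation holds with $u_j^\epsilon$ in place of $U_j^\epsilon$.

Write
\[
A(j+\epsilon)=\frac{ia_j}{\pi\epsilon}+R_j,\qquad A(j-\epsilon)=-\frac{ia_j}{\pi\epsilon}+R_j' .
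\]
When $u_j^\epsilon$ is differentiated, the singular terms cancel, leaving
\[
\frac d{d\epsilon}u_j^\epsilon=-w_{j+1}^*\big(R_{j+1}'U_j^\epsilon+U_j^\epsilon R_j\big)w_j .
\]
For $p=1,\infty$, the $L_p$-norms of $R_j$ and $R_j'$ are at most $\sum_k\|a_k\|_p$. So, as $\epsilon\to0$, the $u_j^\epsilon$ converge in norm to unitaries $u_j$ satisfying \eqref{prod}, and
\begin{equation}\label{rate}
\|u_j^\epsilon-u_j\|_1\le2\epsilon\sum_k\|a_k\|_1 .
\end{equation}

In the general case, choose bounded self-adjoint $a_j^{(n)}$ with sum zero which converge to $a_j$ in $L_1(\tau)$. For fixed $\epsilon$, Duhamel's formula shows that $u_j^\epsilon$ is a Lipschitz function of $(a_1,\dots,a_m)$ in the $L_1$-norm. Together with \eqref{rate}, this shows that the unitaries $u_j^{(n)}$ associated with $(a_k^{(n)})_k$ form a Cauchy sequence in $L_1(\tau)$. Their limits are unitary, and \eqref{prod} follows by passing to the limit in measure.
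\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Necessity is Proposition~\ref{nec}(ii). If $(f_1,\dots,f_m)$ is a Horn tuple, take $a_1,\dots,a_m$ from Theorem~\ref{thmA} and apply Proposition~\ref{propP} to them in reverse order. We obtain operators $x_j=u_j\exp(a_j)$ with $x_1\cdots x_m=\one$. They satisfy $\mu(x_j)=\exp f_j$, and so belong to $L_{\log_+}(\tau)$.
\end{proof}

\begin{rem}
The operators constructed in Theorems~\ref{thmA} and~\ref{thmB} are affiliated with a copy of $\R$. The existence statements therefore hold in every tracial von Neumann algebra of type II$_1$.

The assumption $f_j\in L\log L$ was used only to obtain \eqref{uniform}; everything else needs only integrability. We do not know whether $L\log L$ can be replaced by $L_1$. Our argument also leaves open the exact multiplicative problem for operators of determinant zero.
\end{rem}

\end{document}
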